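\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Cor}[subsubsection]{Corollary}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Rem}[subsubsection]{Remark}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gs}{\mathfrak{s}}
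\newcommand{\gM}{\mathfrak{M}}
\newcommand{\gE}{\mathfrak{E}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\RG}{\on{R\Gamma}}
\newcommand{\Hh}{\mathrm{H}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ord}{\on{ord}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\SSu}{\on{SS}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Prime values of isotrivial polynomials over $\Fq[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bateman--Horn conjecture over $\Fq[t]$, with error exponent $1/2+\epsilon$, for isotrivial polynomials of any degree $n$. These include all separable quadratics, binomials and polynomials with constant coefficients. The field $\Fq$ is fixed, and the only condition on it is that its characteristic be large in terms of $n$ and $\epsilon$.
\end{abstract}

\maketitle
\tableofcontents

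\section{Introduction}

\sssec{} Let $\Fq$ be a finite field of characteristic $p$. Let $F_1,\ldots,F_r\in\Fq[t][x]$ be irreducible and of positive degree in $x$, and suppose that $F=F_1\cdots F_r$ is separable of degree $n$ in $x$. The function field form of the Bateman--Horn conjecture \cite{BH} says that
\begin{equation}
\label{eq_BH}
\sum_{\substack{f\ \mathrm{monic}\\ \deg f=d}}\Lambda(F_1(f))\cdots\Lambda(F_r(f))
\end{equation}
equals $\gS(F)q^d+o(q^d)$ as $d\to\infty$, where $\Lambda$ is the von Mangoldt function and $\gS(F)$ is the singular series. Separability is necessary here, see \cite{CCG}. The usual probabilistic model suggests an error $O(q^{(1/2+\epsilon)d})$. For $n=1$ this bound is the Riemann hypothesis for Dirichlet $L$-functions, proved by Weil. We obtain it for every $n$, provided that $p$ is large in terms of $n,\epsilon$ and that $F$ is \emph{isotrivial}: its roots form a constant configuration up to affine transformations. Examples are $x^2+t$, which gives the analog of Landau's problem on primes $m^2+1$, and more generally $x^n+g(t)$.

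The closest earlier results are due to Sawin and Shusterman. For odd $p$ they proved the conjecture for twin primes when $q>685090p^2$ (\cite{SS1}, Theorem~1.1), and for monic irreducible quadratics when $q>2^{10}3^2e^2p^4$ (\cite{SS2}, Theorem~1.2). For quadratics and somewhat larger $q$, their saving in the exponent is of order $1/p^2$. They also proved cancellation in $\sum_f\mu(F(f))$ for all separable $F$, with a saving that tends to $1/(2p)$ as $q$ grows (\cite{SS2}, Theorem~1.3). These papers leave open the conjecture for $n\ge 3$, the case of prime fields, and the size of the error term.

The other limit, with $d$ fixed and $q\to\infty$, was treated in \cite{Po, BS, En}. Errors close to the square root over a fixed field were obtained by Sawin for short intervals \cite{Sa}.

\sssec{} Here is an outline of the argument. As in \cite{SS1, SS2}, we expand $\Lambda$ as a sum over divisors weighted by $\mu$. Divisors of $F(f)$ of degree $\alpha$ up to about $d$ give the main term. For larger $\alpha$ we must sum $\mu(a)$ over a $d$-dimensional variety $Y_\alpha$ of pairs $(f,a)$ with $a\mid F(f)$. Our main geometric result, Theorem~\ref{Th_geom}, says that the corresponding cohomology with compact support vanishes almost down to the middle degree.

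Rescaling $f$, we degenerate the equation $F(f)=0$ to $f^n=0$. The cohomology in question becomes the costalk of a complex of nearby cycles $\Psi$ along $f=0$. We cannot calculate $\Psi$ where $a$ has a root of multiplicity $\ge p$, and the proof is arranged so that we never have to. Fix a large integer $N$ and a set $Q$ of just over $\alpha/N$ points of the line. The space of divisors $a$ is covered by the open sets $\{\ord_z a<N\}$ with $z\in Q$, and the \v{C}ech complex of this cover is short. By Artin's vanishing theorem, it remains to understand how $\Psi$ behaves when fewer than $N$ roots of $a$ collide at a point of $Q$.

Isotriviality provides changes of the local coordinate that separate such a collision from all the other roots, however wild these may be. This works outside a locus of small dimension. The collision itself is a problem of bounded degree, so for large $p$ it can be solved over $\CC$. This is done by Morse theory in Appendix~\ref{App}.

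The use of vanishing cycles to control cohomology above the middle degree goes back to Katz's appendix to \cite{Ho}, and was applied to factorization problems in \cite{Sa, SS1}. Artin's theorem is combined with local product decompositions in \cite{SS2}. For configuration spaces, linear vanishing ranges are obtained by topological methods in \cite{ES, Ma}. The control at infinity in the appendix is in the spirit of Broughton's tame polynomials \cite{Bro}.

\sssec{Organization} Section~\ref{S_main} contains the statements and reduces Theorem~\ref{Th_geom} to four propositions. Three of them are proved in Sections~\ref{S_contr}--\ref{S_strata}, and the fourth in Appendix~\ref{App}. The arithmetic results are deduced in Section~\ref{S_arith}.

\ssec{Notation}

The letter $\varpi$ denotes a monic prime of $\Fq[t]$, and $|g|=q^{\deg g}$. The functions $\Lambda$ and $\mu$ ignore nonzero constant factors and vanish at $0$. We write $\cP_e$ for the affine space of monic polynomials of degree $e$.

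Fix a prime $\ell$, assume $p>\ell$, and put $k=\bar{\mathbb F}_p$. Sheaves are constructible $\bar\QQ_\ell$-sheaves, functors are derived, and Tate twists are dropped. If $Z$ is locally closed, $K|^!_Z$ is the $!$-restriction of $K$ to $Z$. A family of reduced finite schemes of constant degree defines a rank one local system $\sgn$ on the base, through the sign of the monodromy permutation. At a squarefree $a\in\Fq[t]$ its trace of Frobenius is $(-1)^{\deg a}\mu(a)$.

For a complex $M$ on $X\times\Gm$ we call $h$ the coordinate on $\Gm$. We write $M_1$ for the restriction of $M$ to $h=1$, and $\Psi(M)$ for its nearby cycles at $h=0$.

\sssec{}
\label{ss_level}
A complex $K$ has \emph{level $\le y$} if $\dim\on{supp}\mathcal H^i(K)\le y-i$ for all $i$, that is, if it lies in perverse degrees $\le y$. We use the following standard facts (\cite{BBD}, Section~4; \cite{Il}, Section~4).
\begin{itemize}
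\item[L1)] If $K$ has level $\le y$ on an affine variety $X$, then $\Hh^i(X,K)=0$ for $i>y$. This is Artin's theorem.
\item[L2)] The $!$-restriction to a closed subset given by $c$ equations raises the level by at most $c$.
\item[L3)] Pull-back by a smooth surjection of relative dimension $c$ raises the level by exactly $c$, and commutes with $!$-restrictions. Exterior products add levels and commute with $!$-restrictions.
\item[L4)] The functor $\Psi$ commutes with smooth pull-back, proper direct image, duality, and exterior products over the $h$-line. If $M$ is a sheaf whose support has fibres of dimension $\le y$ over $\Gm$, then $\Psi(M)$ has level $\le y$.
\end{itemize}

\section{Main results}
\label{S_main}

\ssec{The vanishing theorem}

\sssec{}
\label{ss_data}
Fix distinct $c_1,\ldots,c_n\in k$ and an integer $\nu\ge1$ prime to $p$ such that the set $\{c_i\}$ is stable under the $\nu$-th roots of unity. Define $P\in k[x,y]$ by
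$$
P(x,\beta^\nu)=\prod_{i=1}^n(x-c_i\beta),\qquad\text{so that}\quad P(ux,u^\nu y)=u^nP(x,y).
$$
Let $b,\gm,G_0\in k[t]$ be nonzero, and let every root of $b$ be a root of $\gm$. Put $D=\deg G_0$, and assume $\nu D>\deg b$ and $D\ge\deg\gm$. The affine space
$$
\cA=\{G\in k[t]\mid G\equiv G_0\bmod\gm,\ \ \deg(G-G_0)<D\}
$$
has dimension $\delta=D-\deg\gm$. For $G\in\cA$ the polynomial $P(G,b)$ has degree $nD$.

Let $Y_\alpha$ be the variety of pairs $(G,a)\in\cA\times\cP_\alpha$ such that $a$ is squarefree, prime to $\gm$, and divides $P(G,b)$. It is quasi-finite over $\cA$ and carries the local system $\sgn$ of $a$.

\begin{Thm}
\label{Th_geom}
Given $n\ge1$ and $\epsilon>0$, there are $p_1$ and $C_1$ with the following property. If $p>p_1$, then for all data as in Section~\ref{ss_data} and all $\alpha\ge\delta$,
$$
\Hh^i_c(Y_\alpha,\sgn)=0\qquad\text{for}\quad i>\delta+\epsilon D+6\deg\gm+C_1.
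$$
\end{Thm}

\ssec{Prime values}

\begin{Def} A separable polynomial $F\in\Fq[t][x]$ with roots $\theta_1,\ldots,\theta_n$ is isotrivial if $n=1$, or if $(\theta_i-\theta_1)/(\theta_2-\theta_1)\in k$ for all $i$.
\end{Def}

Every separable polynomial of degree $2$ is isotrivial. So are the binomials $g_1x^n+g_2$ with $p\nmid n$, the separable elements of $\Fq[x]$, and the products $\prod_i(x+c_ig_1)$ with distinct $c_i\in\Fq$. Here $g_1,g_2\in\Fq[t]$ are nonzero. The class is stable under substitutions $x\mapsto g_1x+g_2$.

\sssec{} Let $\rho(\varpi)$ be the number of roots of $F$ in $\Fq[t]/(\varpi)$. Put
$$
\gS(F)=\prod_\varpi\Bigl(1-\frac{\rho(\varpi)}{|\varpi|}\Bigr)\Bigl(1-\frac1{|\varpi|}\Bigr)^{-r},
$$
the factors being grouped by degree. The product converges, and is positive unless $\rho(\varpi)=|\varpi|$ for some $\varpi$.

\begin{Thm}
\label{Th_BH}
Given $n\ge1$ and $\epsilon>0$, there is $p_0$ such that the following holds for every finite field $\Fq$ of characteristic $p>p_0$. Let $F_1,\ldots,F_r\in\Fq[t][x]$ be irreducible of positive degree in $x$, and let $F=F_1\cdots F_r$ be separable and isotrivial of degree $n$. Then
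$$
\sum_{f\in\cP_d(\Fq)}\Lambda(F_1(f))\cdots\Lambda(F_r(f))=\gS(F)\,q^d+O\bigl(q^{(1/2+\epsilon)d}\bigr).
$$
The implied constant depends only on $q$, $F$ and $\epsilon$.
\end{Thm}

For large $d$ the degree $d_i$ of $F_i(f)$ is the same for all $f\in\cP_d(\Fq)$. The theorem and its proof also give the following.

\begin{Cor}
\label{Cor_main}
Under the same assumptions:

\noindent i) the number of $f\in\cP_d(\Fq)$ such that all $F_i(f)$ are irreducible is
$$
\frac{\gS(F)\,q^d}{d_1\cdots d_r}+O\bigl(q^{(1/2+\epsilon)d}\bigr);
$$
ii) one has $\sum_{f\in\cP_d(\Fq)}\mu(F(f))=O(q^{(1/2+\epsilon)d})$.
\end{Cor}

\begin{Rem} Prime fields are allowed. We do not make $p_0$ explicit. We prove nothing about polynomials that are not isotrivial, such as $x(x+1)(x+t)$: the proof of Lemma~\ref{Lm_subst} does not apply to them.
\end{Rem}

\ssec{Plan of the proof of Theorem~\ref{Th_geom}}

\sssec{} We may assume $\alpha\le nD$, since otherwise $Y_\alpha$ is empty. Put $V=\Hh^0(\PP^1,\mathcal O(D))$, and let $\gM$ be the divisor of zeros of $\gm$ on $\mathbb A^1$ plus the point $\infty$. Then $\cA$ consists of the $G\in V$ that agree with $G_0$ on $\gM$. As a section of $\mathcal O(\nu D)$, the polynomial $b$ vanishes only at points of $\gM$.

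Let $\Div_\alpha$ be the projective space of effective divisors of degree $\alpha$ on $\PP^1$, and put $X=V\times\Div_\alpha$. Let $M$ be the sheaf on $X\times\Gm$ obtained by extending $\sgn$ by zero from the locus $(G/h,a)\in Y_\alpha$. On this locus $G-hG_0$ vanishes on $\gM$, and $P(G,h^\nu b)$ vanishes on $a$. Hence every point $(G,a)$ in the support of $\Psi=\Psi(M)$ has the property
\begin{equation}
\label{eq_supp}
G\ \text{vanishes on the subscheme}\ \gM\ \text{and at every point of}\ a.
\end{equation}
The first step is to recover $Y_\alpha$ from $\Psi$.

\begin{Pp}
\label{Pp_contr}
Let $\Gm$ act linearly with positive weights on a vector space $E$, trivially on a variety $T$, and with a positive weight prime to $p$ on the $h$-line. Let $\pi:E\times T\to T$ be the projection. For an equivariant complex $K$ on $E\times T\times\Gm$ one has
$$
\Psi(K)|^!_{0\times T}\simeq\pi_!K_1.
$$
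\end{Pp}

\sssec{} A collision of $m$ roots of $a$ is modelled on the varieties
$$
Y^{\loc}_{e,m}=\Bigl\{(W,a)\in\cP_e\times\cP_m\Bigm| a\ \text{is squarefree and divides}\ \prod_i(W-c_i)\Bigr\}.
$$

\begin{Pp}
\label{Pp_loc}
Given $n$ and $\eta>0$, there is $C\ge 0$ with the following property. For every $N$ there is $p_2$ such that, for $p>p_2$, all distinct $c_1,\ldots,c_n\in k$ and all $1\le e\le m<N$,
$$
\Hh^i_c(Y^{\loc}_{e,m},\sgn)=0\qquad\text{for}\quad i>e+\eta m+C.
$$
\end{Pp}

It is essential that $C$ does not depend on $N$.

\sssec{} Fix $\eta$, $C$, $N$ and $p>\max(N,p_2)$. Put $s=\lfloor\alpha/N\rfloor+1$. For a nonzero $G\in V$ vanishing on $\gM$, the quotient $G^\nu/b$ is a rational function on $\PP^1$. Consider the form
$$
\omega_G=\frac1\nu\,d\log(G^\nu/b).
$$
Its poles are simple and lie among the zeros of $G$. Call a section $G\in V$ vanishing on $\gM$ \emph{exceptional} if $G=0$, or $\omega_G=0$, or $\omega_G$ has fewer than $s+2\deg\gM$ zeros outside the zeros of $G$, counted with multiplicity. Let $\gE\subset V$ be the closure of the set of exceptional sections. It is a cone.

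\begin{Pp}
\label{Pp_cone}
One has $\dim\gE\le 4D/p+2s+6\deg\gM+4$.
\end{Pp}

\sssec{} Put $c=\dim\gE$. Choose a linear subspace $H\subset V$ of codimension $c$ with $H\cap\gE=\{0\}$, and put $H^\circ=H-\{0\}$. Choose a set $Q$ of $s$ points of $\PP^1$ outside $\gM$.

Let $S\subset Q$ be nonempty. For tuples $\bm e,\bm m\in\ZZ^S$ with $0\le e_z\le m_z<N$, put $|\bm m|=\sum_z m_z$ and
\begin{align*}
\Sigma_{\bm m}&=\{a\in\Div_\alpha\mid\ord_za=m_z\ \text{for}\ z\in S\},\\
V_{\bm e}&=\{G\in V\mid\min(\ord_zG,m_z)=e_z\ \text{for}\ z\in S\}.
\end{align*}
We only consider $|\bm m|\le\alpha$. Then $\Sigma_{\bm m}$ is a symmetric power of $\PP^1-S$, so it is affine.

\begin{Pp}
\label{Pp_strata}
For $Z=(V_{\bm e}\cap H^\circ)\times\Sigma_{\bm m}$ the complex $\RG(Z,\Psi|^!_Z)$ lies in degrees $\le\delta+c+\eta\alpha+Cs$.
\end{Pp}

\sssec{Proof of Theorem~\ref{Th_geom}}
Proposition~\ref{Pp_contr} gives an exact triangle
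$$
\RG_c(Y_\alpha,\sgn)\to\RG(H\times\Div_\alpha,\Psi|^!)\to\RG(H^\circ\times\Div_\alpha,\Psi|^!),
$$
where $\Psi|^!$ is the $!$-restriction to the indicated subset. The projection $\pr:X\to V$ is proper, and $\pr_*M$ is a sheaf whose support has fibres of dimension $\le\delta$ over $\Gm$. By L4), $\pr_*\Psi$ has level $\le\delta$. By L2) and L1), the middle term lies in degrees $\le\delta+c$.

Since $sN>\alpha$, the $s$ open sets $\{\ord_za<N\}$, $z\in Q$, cover $H^\circ\times\Div_\alpha$. Their intersection over $z\in S$ is stratified by the sets $Z$ of Proposition~\ref{Pp_strata}. Its cohomology is therefore a successive extension of the complexes $\RG(Z,\Psi|^!_Z)$. By the \v{C}ech spectral sequence, the third term lies in degrees $\le\delta+c+\eta\alpha+Cs+s-1$.

Thus $\Hh^i_c(Y_\alpha,\sgn)=0$ for $i>\delta+c+\eta\alpha+(C+1)s$. By Proposition~\ref{Pp_cone} and the inequality $\alpha\le nD$, this bound is at most
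$$
\delta+D\Bigl(\frac4p+\eta n+\frac{(C+3)n}N\Bigr)+6\deg\gM+C+7.
$$
Choose first $\eta$, then $N$, then $p_1$ so that the coefficient of $D$ is at most $\epsilon$. \qed

\section{Passing to the special fibre}
\label{S_contr}

\noindent This section proves Proposition~\ref{Pp_contr}. We use the contraction lemma (\cite{Bra}, Lemma~6): if $\Gm$ contracts an affine space over $T$ to its zero section, then the direct image to $T$ of an equivariant complex maps isomorphically to its $*$-restriction to the zero section.

\sssec{Proof of Proposition~\ref{Pp_contr}}
Extracting a root of $h$ does not change $\Psi(K)$, so we may assume that $h$ has weight one. Then $K$ is the pull-back of $K_1$ under $(x,y,h)\mapsto(h^{-1}\cdot x,y)$. By duality it suffices to show that the natural map
$$
\pi_*K_1=\Psi(\pi_*K)\to\Psi(K)|_{0\times T}
$$
is an isomorphism. Let $R$ be its cone. The inertia group $I$ at $h=0$ acts on $R$.

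The points of $0\times T$ are fixed by $\Gm$. So every stalk cohomology group of $R$ is isomorphic, as a representation of $I$, to its pull-backs under all the maps $h\mapsto uh$, $u\in k^*$. By a theorem of Verdier, such a representation is tame (\cite{Ve}, Section~1; see also \cite{Ka}, Section~4.1). It is also quasi-unipotent, by the local monodromy theorem. Looking at the lowest nonzero cohomology of a stalk, we see that it is enough to prove $\RG(I,R\otimes\cL)=0$ for every Kummer sheaf $\cL$ of finite order on $\Gm$.

Let $j$ denote the inclusion of $\{h\ne0\}$. Then $\RG(I,R\otimes\cL)$ is the cone of
$$
\bigl(j_*\pi_*(K\otimes\cL)\bigr)|_{T\times0}\to\bigl(j_*(K\otimes\cL)\bigr)|_{0\times T\times0}.
$$
The complex $K\otimes\cL$ is equivariant for a power of the given action. By the contraction lemma, the direct image of $K\otimes\cL$ to $T$ maps isomorphically to both sides. \qed

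\section{The exceptional cone}
\label{S_cone}

\noindent This section proves Proposition~\ref{Pp_cone}. For exceptional $G$ the form $\omega_G$ has few distinct zeros, and we show that it is almost determined by these zeros and its residues.

\sssec{Proof of Proposition~\ref{Pp_cone}}
Divide the nonzero exceptional $G$ into finitely many families by fixing the orders of $G$ at the points of $\gM$ and the multiplicities of its other zeros. Let $x_1,\ldots,x_u$ be the zeros outside $\gM$ whose multiplicities $e_1,\ldots,e_u$ are prime to $p$. There are at most $D/p$ further zeros outside $\gM$. Together with a scalar they account for at most $D/p+1$ parameters. They do not affect the form
$$
\omega_G=\omega_0+\sum_{i=1}^u\frac{e_i\,dt}{t-x_i},
$$
in which $\omega_0$ depends only on the family. If $\omega_G=0$, then $u=0$ and there are no other parameters.

Suppose $\omega_G\ne0$. The $x_i$ are poles of $\omega_G$, so the number of distinct zeros of $\omega_G$ is at most
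$$
B=(s+2\deg\gM)+\deg\gM+D/p.
$$
The divisor of zeros $\sum_w n_ww$ of $\omega_G$ therefore depends on at most $B$ parameters. Its degree is the number of poles minus $2$, so it lies between $u-2$ and $D$.

Fix this divisor, and consider the scheme of tuples $(x_i)$ for which the form vanishes on it. A tangent vector $(\dot x_i)$ is determined by the function
$$
\psi=\sum_i\frac{e_i\dot x_i}{t-x_i}.
$$
The variation of the form is $-d\psi$, so $d\psi$ vanishes to order $n_w$ at each $w$. This means that the Taylor polynomial of $\psi$ of degree $n_w$ at $w$ involves only exponents divisible by $p$. These Taylor polynomials range over a space of dimension at most $\sum_w(n_w/p+1)\le D/p+B$. The functions $\psi$ for which they all vanish have at most $u$ prescribed simple poles and at least $u-2$ prescribed zeros. They form a space of dimension at most $3$.

Hence the family has dimension at most $(D/p+1)+B+(D/p+B+3)$, which is the asserted bound. \qed

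\section{Nearby cycles along the strata}
\label{S_strata}

\noindent This section proves Proposition~\ref{Pp_strata}. We first show that, away from $\gE$, the sheaf $M$ is an exterior product locally in the smooth topology (Lemma~\ref{Lm_subst}). The factors at the points of $S$ are estimated by Proposition~\ref{Pp_loc}, and this settles the strata with $\bm e\ne\bm m$, which are affine. The stratum $\bm e=\bm m$ need not be affine. It requires a separate argument, and this is where the assumption $\alpha\ge\delta$ enters.

\ssec{Separating the points of $S$}

\sssec{}
\label{ss_split}
Fix $S$ and $\bm m$, and put $\alpha'=\alpha-|\bm m|$. Let $\cU$ be the variety of pairs $(a',\bar G)$, where $a'\in\Div_{\alpha'}$ and $\bar G$ is a section of $\mathcal O(D)$ over the finite scheme $a'+\gM$. Let $M_\cU$ be the extension by zero to $\cU\times\Gm$ of $\sgn$ from the locus where
$$
a'\ \text{is reduced and disjoint from}\ \gM,\qquad\bar G|_\gM=hG_0|_\gM,\qquad P(\bar G,h^\nu b)|_{a'}=0.
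$$
For $m\ge0$ let $\cU_m$ be the variety of pairs $(a,g)$, where $a\in\cP_m$ is a polynomial in $\tau$ and $g\in k[\tau]/(a)$. Let $M^{\loc}_m$ be the extension by zero to $\cU_m\times\Gm$ of $\sgn$ from the locus where $a$ is squarefree and $\prod_i(g-hc_i)=0$. For $0\le e\le m$ put
$$
T_{e,m}=\{(a,g)\in\cU_m\mid a=\tau^m,\ \min(\ord g,m)=e\}.
$$

For $z\in S$ put $\tau=t-z$, and choose a $\nu$-th root $\beta$ of $b$ on an \'etale neighbourhood of $z$. There is an \'etale neighbourhood $\wt X$ of $V\times\Sigma_{\bm m}$ in $X$ over which $a$ splits as a disjoint sum $a'+\sum_{z\in S}a_z$, with $a_z$ deforming $m_zz$ and with $\beta$ defined on $a_z$. We shrink $\wt X$ so that the equations $a_z=m_zz$ cut out exactly $V\times\Sigma_{\bm m}$. There are maps
$$
\lambda':\wt X\to\cU,\qquad\lambda:\wt X\to\cU_{\bm m}:=\prod_{z\in S}\cU_{m_z},
$$
given by $(a',G|_{a'+\gM})$ and by the pairs $(a_z,(G/\beta)|_{a_z})$. Let $M^{\loc}$ be the exterior product of the $M^{\loc}_{m_z}$ over $\Gm$, and put $M'=\lambda'^*M_\cU$. On $\wt X\times\Gm$ we have
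\begin{equation}
\label{eq_tensor}
M=M'\otimes\lambda^*M^{\loc}.
\end{equation}
The map $(\lambda',\lambda)$ is in general far from smooth. We correct it by changes of coordinate.

\begin{Lm}
\label{Lm_subst}
Let $x=(G,a)\in V_{\bm e}\times\Sigma_{\bm m}$ satisfy \eqref{eq_supp}, with $G\notin\gE$. There are smooth maps
$$
\wt X\xleftarrow{\ \pr\ }\cW\xrightarrow{\ (\sigma',\sigma)\ }\cU\times\cU_{\bm m},
$$
with $x$ in the image of $\pr$, such that
\begin{itemize}
\item[i)] $\pr^*M'\simeq\sigma'^*M_\cU$ and $\pr^*\lambda^*M^{\loc}\simeq\sigma^*M^{\loc}$;
\item[ii)] $\pr^{-1}(V_{\bm e}\times\Sigma_{\bm m})=\sigma^{-1}(\prod_zT_{e_z,m_z})$ as sets;
\item[iii)] if $\bm e=\bm m$, then $\sigma=\lambda\circ\pr$.
\end{itemize}
\end{Lm}

\begin{proof}
1) Let $w$ run through the points of $a+\gM$. Let $m_w$ and $j_w$ be the multiplicities of $w$ in $a$ and in $\gM$. Use the coordinate $\tau=t-w$, or $\tau=1/t$ at infinity, and the standard trivialization of $\mathcal O(1)$ near $w$. Put
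$$
\kappa_w=\begin{cases}j_w+1&\text{if}\ w\in\gM,\\ 1&\text{if}\ w\in S,\\ 0&\text{otherwise.}\end{cases}
$$
Consider the substitutions $\phi_w=\tau+\tau^{\kappa_w}v_w(\tau)$, where $v_w$ is a polynomial of degree $<m_w+j_w$. If $w\in S$ and $e_w=m_w$, we require $v_w=0$. Let $\Xi$ be the vector space of such tuples $(v_w)$, and let $R$ be the henselian local ring of $\wt X\times\Xi$ at $(x,0)$.

Over $R$ the universal divisor is a sum of parts $a_w$, each given by a monic polynomial reducing to $\tau^{m_w}$. Let $\wt a_w$ be the monic factor of $a_w(\phi_w)$ that reduces to $\tau^{m_w}$. Then $\phi_w$ induces an isomorphism
\begin{equation}
\label{eq_iso}
R[\tau]/(a_w)\simeq R[\tau]/(\wt a_w),
\end{equation}
because it does so over the residue field. The quotient $b(\tau)/b(\phi_w)$ defines a unit of $R[\tau]/(\wt a_w\tau^{j_w})$. For $w\in\gM$ this makes sense since $\phi_w/\tau$ is a unit. This unit is congruent to $1$ modulo $\tau^{j_w}$ and modulo the maximal ideal of $R$. Let $u_w$ be its unique $\nu$-th root with the same properties, and put
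$$
\wt G_w=u_w\,G(\phi_w)\in R[\tau]/(\wt a_w\tau^{j_w}).
$$
The pairs $(\wt a_w,\wt G_w)$ with $w\notin S$ define $\sigma'$. The pairs $(\wt a_z,\wt G_z/\beta)$ with $z\in S$ define $\sigma$. Both maps are defined on an \'etale neighbourhood $\cW$ of $(x,0)$.

We have $\wt G_w\equiv G\bmod\tau^{j_w}$, and by the homogeneity of $P$,
$$
P(\wt G_w,h^\nu b(\tau))=u_w^n\,P(G(\phi_w),h^\nu b(\phi_w)).
$$
The substitutions fix the points of $\gM$ and of $S$. Together with \eqref{eq_iso}, this gives i) and ii). Property iii) holds by construction.

\smallskip\noindent
2) It remains to check that $(\sigma',\sigma)$ has surjective differential at $(x,0)$, and then to shrink $\cW$. The divisor $a$ varies freely, so we may use its variation to prescribe that of the $\wt a_w$. When the $\wt a_w$ are kept fixed, the variation of $\wt G_w$ is
$$
\dot G+\tau^{\kappa_w}\dot v_w\Bigl(\frac{dG}{d\tau}-\frac G{\nu b}\frac{db}{d\tau}\Bigr)=\dot G+\tau^{\kappa_w}\dot v_w\,G\,\frac{\omega_G}{d\tau}.
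$$
Put $k_w=\kappa_w+\ord_wG+\ord_w\omega_G$. It suffices that $V\to\bigoplus_wk[\tau]/(\tau^{k_w})$ be onto. This also covers the points $w\in S$ where we required $v_w=0$, since there $k_w\ge\ord_wG\ge m_w$.

By \eqref{eq_supp}, every $w$ is a zero of $G$. At any zero of $G$ we have $\ord G+\ord\omega_G\ge0$. The divisor of $\omega_G$ has degree $-2$, and $G$ is not exceptional. Hence
$$
\sum_wk_w\le\sum_w\kappa_w+D-2-(s+2\deg\gM)\le D-2.
$$
Sections of $\mathcal O(D)$ can be prescribed on any divisor of degree $\le D+1$, so the map is onto.
\end{proof}

\ssec{The affine strata}

\begin{Lm}
\label{Lm_local}
For $0\le e\le m<N$, the complex $\Psi(M^{\loc}_m)|^!_{T_{e,m}}$ has level $\le m+\eta m+C$.
\end{Lm}

\begin{proof}
The case $m=0$ is trivial. If $e=0<m$, then $\prod_i(g-hc_i)$ is invertible near $T_{0,m}\times\{h=0\}$, and the complex is zero.

Let $e\ge1$. Substitutions in $\tau$ that fix $0$ act on $\cU_m$ \'etale locally along $a=\tau^m$, as in the preceding proof. They preserve $M^{\loc}_m$ and $T_{e,m}$. Since $e<p$, they act transitively on $T_{e,m}$. So we may work near the point $(\tau^m,\tau^e)$.

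Let $K$ be the pull-back of $M^{\loc}_m$ under the map $\cP_e\times\cP_m\to\cU_m$, $(W,a)\mapsto(a,W\bmod a)$. Composing this map with the substitutions $\tau+\tau v(\tau)$, $\deg v<m$, gives a map that is smooth at $W=\tau^e$, $a=\tau^m$, $v=0$. Indeed, $\dot W$ supplies the polynomials of degree $<e$, and $e\tau^e\dot v$ supplies the multiples of $\tau^e$. The preimage of $T_{e,m}$ is given by $(W,a)=(\tau^e,\tau^m)$.

Rescaling $\tau$ contracts $\cP_e\times\cP_m$ to this point, and $K$ is equivariant if $h$ has weight $e$. By Proposition~\ref{Pp_contr}, the costalk of $\Psi(K)$ at this point is $\RG_c(Y^{\loc}_{e,m},\sgn)$. By Proposition~\ref{Pp_loc} it lies in degrees $\le e+\eta m+C$. Since $\dim\cU_m-\dim(\cP_e\times\cP_m)=m-e$, the lemma follows from L3).
\end{proof}

\sssec{Proof of Proposition~\ref{Pp_strata} for $\bm e\ne\bm m$}
For fixed $h$, the locus defining $M_\cU$ is quasi-finite over $\Div_{\alpha'}$. So $\Psi(M_\cU)$ has level $\le\alpha'$. This is all we need to know about the points outside $S$. By L3), L4) and Lemma~\ref{Lm_local}, the $!$-restriction of $\Psi(M_\cU\boxtimes M^{\loc})$ to $\cU\times\prod_zT_{e_z,m_z}$ has level at most
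$$
\alpha'+\sum_{z\in S}(m_z+\eta m_z+C)\le\alpha+\eta\alpha+Cs.
$$
We have $\dim X=\alpha+\delta+\deg\gM$ and $\dim(\cU\times\cU_{\bm m})=2\alpha+\deg\gM$. By Lemma~\ref{Lm_subst} and L3), the $!$-restriction of $\Psi$ to $(V_{\bm e}-\gE)\times\Sigma_{\bm m}$ has level $\le\delta+\eta\alpha+Cs$. (Near the points where \eqref{eq_supp} fails, it is zero.)

Since $\bm e\ne\bm m$, the set $V_{\bm e}$ does not contain $0$. It is defined by the vanishing of some linear forms and the nonvanishing of others. So $Z=(V_{\bm e}\cap H)\times\Sigma_{\bm m}$ is affine, and it is cut out by $c$ equations in $(V_{\bm e}-\gE)\times\Sigma_{\bm m}$. Now apply L2) and L1). \qed

\ssec{The closed stratum}

\sssec{} Let $\bm e=\bm m$. Then $L=V_{\bm m}$ is the linear space of sections vanishing on $\sum_zm_zz$. The product $\prod_zT_{m_z,m_z}$ is a single point $o$, and $\lambda^{-1}(o)=L\times\Sigma_{\bm m}$. Let $M''$ be the restriction of $M'$ to $L\times\Sigma_{\bm m}\times\Gm$, and put $A=\Psi(M^{\loc})|^!_o$. By Lemma~\ref{Lm_local},
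\begin{equation}
\label{eq_A}
A\ \text{lies in degrees}\ \le|\bm m|+\eta\alpha+Cs.
\end{equation}

\begin{Lm}
\label{Lm_closed}
Over $(L-\gE)\times\Sigma_{\bm m}$ there is an isomorphism $\Psi|^!_{L\times\Sigma_{\bm m}}\simeq\Psi(M'')\otimes A$.
\end{Lm}

\begin{proof}
Let $i:L\times\Sigma_{\bm m}\to\wt X$ be the inclusion. By \eqref{eq_tensor} there are globally defined natural maps
$$
\Psi(M'')\otimes A\gets i^*\Psi(M')\otimes A\to i^!\bigl(\Psi(M')\otimes\lambda^*\Psi(M^{\loc})\bigr)\to i^!\Psi(M).
$$
They commute with smooth base change. Suppose for a moment that $\wt X$ is replaced by $\cU\times\cU_{\bm m}$, and $\lambda',\lambda$ by the projections. Then the maps are isomorphisms by L3) and L4). By Lemma~\ref{Lm_subst} i) and iii), the actual situation and this one have a common smooth cover near each point of $(L-\gE)\times\Sigma_{\bm m}$ satisfying \eqref{eq_supp}. At the remaining points, $G$ fails to vanish on $\gM$ or at a point of $a'$, and all four complexes are zero.
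\end{proof}

\sssec{Proof of Proposition~\ref{Pp_strata} for $\bm e=\bm m$}
If $|\bm m|\ge\delta$, no nonzero element of $L$ vanishes on $\gM$, and $\Psi|^!_Z=0$. Assume $|\bm m|<\delta$. Then $\cA\cap L$ has dimension $\delta'=\delta-|\bm m|$.

The sheaf $M''_1$ is the extension by zero of $\sgn$ from the variety $Y'$ of pairs $(G,a')$, where $G\in\cA\cap L$ and $a'$ is a reduced divisor of $P(G,b)$ of degree $\alpha'$ that avoids $\gM$ and $S$. We have $\dim Y'\le\delta'$. Moreover, $Y'\to\Sigma_{\bm m}$ is quasi-finite. Indeed, for given $a'$ there are finitely many possible restrictions of $G$ to $a'+\sum_zm_zz+\gM$. This divisor has degree $\alpha+\deg\gM\ge D+1$ because $\alpha\ge\delta$, so the restriction determines $G$.

By Proposition~\ref{Pp_contr}, it follows that $\Psi(M'')|^!_{0\times\Sigma_{\bm m}}$ is a sheaf of level $\le\delta'$. Consider the triangle
$$
\RG(0\times\Sigma_{\bm m},\Psi(M'')|^!)\to\RG((L\cap H)\times\Sigma_{\bm m},\Psi(M'')|^!)\to\RG(Z,\Psi(M'')|^!).
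$$
The first term lies in degrees $\le\delta'$ by L1). The second lies in degrees $\le\delta'+c$ by L4), L2) and L1). Hence the third lies in degrees $\le\delta'+c$. Lemma~\ref{Lm_closed} and \eqref{eq_A} finish the proof. \qed

\section{Proof of Theorem~\ref{Th_BH}}
\label{S_arith}

\noindent Throughout this section $p>2n$ and $d$ is large. Implied constants may depend on $q$, $F$ and $\epsilon$.

\sssec{} Let $\theta\in\Fq(t)$ be the mean of the roots of $F$. Put $\beta=\theta_2-\theta_1$, or $\beta=1$ if $n=1$. By isotriviality, $\theta_i=\theta+c_i\beta$ with distinct $c_i\in k$. The Galois group of $k(t)$ acts on $\beta$ through a character with values in $k^*$. Its image is the group of $\nu$-th roots of unity for some $\nu$ prime to $p$. This group preserves $\{c_i\}$, and $\beta^\nu\in k(t)$.

Choose a nonzero $\gs\in k[t]$ such that $\gs\theta$ and $b=(\gs\beta)^\nu$ are polynomials. Choose a monic square $\gn\in\Fq[t]$ that vanishes at all roots of $\gs$, of $b$, and of the leading coefficient and the discriminant of $F$. Put $\delta=d-\deg\gn$. For a class $f_0$ modulo $\gn$ and $\bm\alpha=(\alpha_1,\ldots,\alpha_r)$, put $\alpha=\sum_i\alpha_i$ and
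$$
S_{\bm\alpha}=\sum_{\substack{f\in\cP_d(\Fq)\\ f\equiv f_0\bmod\gn}}\ \sum_{\substack{a_i\in\cP_{\alpha_i}(\Fq),\ (a_i,\gn)=1\\ a_i\mid F_i(f)}}\mu(a_1)\cdots\mu(a_r).
$$
The $a_i$ occurring here are automatically pairwise coprime.

\begin{Pp}
\label{Pp_sum}
If $p$ is large in terms of $n$ and $\epsilon$, then $S_{\bm\alpha}=O(q^{(1/2+\epsilon)d})$ uniformly for $\alpha\ge\delta$.
\end{Pp}

\begin{proof}
We may assume $\alpha\le nd+O(1)$. Let $Y$ be the $\Fq$-variety of tuples $(f,a_1,\ldots,a_r)$ as in the sum, with $a=\prod_i a_i$ squarefree. Put $G=\gs(f-\theta)$, $\gm=\gs\gn$ and $D=d+\deg\gs$. Then $G$ runs through an affine space $\cA$ as in Section~\ref{ss_data}. The polynomial $P(G,b)$ is $\gs^nF(f)$ divided by the leading coefficient of $F$. So $Y_k$ is open and closed in $Y_\alpha$.

Let $S^{(j)}$ be the analog of $S_{\bm\alpha}$ over $\mathbb F_{q^j}$. By the trace formula, $S^{(j)}=\sum_\gamma n_\gamma\gamma^j$, with integers $n_\gamma$ and distinct eigenvalues $\gamma$ of Frobenius on $\Hh^*_c(Y_k,\sgn)$. Eigenvalues on $\Hh^i_c$ have absolute value $\le q^{i/2}$ by \cite{De}. So Theorem~\ref{Th_geom} gives $|\gamma|=O(q^{(1+\epsilon)d/2})$. It remains to prove that $\sum_\gamma|n_\gamma|\le C_2^d$ with $C_2$ depending only on $n$, for then we may take $p>C_2^{2/\epsilon}$.

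We use Bombieri's theorem \cite{Bo}: the $L$-function of the exponential sums attached to a polynomial of degree $\le g$ in $R$ variables has at most $(4g+5)^R$ zeros and poles in total. Let $\chi$ be a nontrivial additive character of $\Fq$, and put $\mathfrak g=\sum_{y\in\Fq}\chi(y^2)$. For squarefree $a$ the Hasse--Davenport relation gives
$$
\sum_{y\in\Fq[t]/(a)}\chi(\on{Tr}y^2)=\mu(a)(-\mathfrak g)^\alpha.
$$
Here $\on{Tr}y^2$ is the coefficient of $t^{\alpha-1}$ in the remainder of $y^2\,da/dt$ modulo $a$.

Take as variables the coefficients of the following polynomials: $f$, the $a_i$, the cofactors $F_i(f)/a_i$, the product $a$, the polynomial $y$, and the quotient and remainder of $y^2\,da/dt$ by $a$. Add the coefficients of polynomials $u,v$ with
$$
ua+v\gn\,da/dt=1,\qquad\deg v<\alpha,\quad\deg u<\alpha+\deg\gn.
$$
Such $u,v$ exist exactly when $a$ is squarefree and prime to $\gn$, and they are then unique. All relations between these variables have degree $\le\max(n,3)$. Detect each relation $E=0$ by summing $\chi(\xi E)$ over a new variable $\xi$.

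We obtain a polynomial of degree $\le n+3$ in at most $C_3nd$ variables, where $C_3$ is absolute. Its exponential sum over $\mathbb F_{q^j}$ is $S^{(j)}$ times the $j$-th power of a nonzero constant. Bombieri's theorem gives the required bound.
\end{proof}

\sssec{The main term}
Let $\rho_i(\varpi)$ be the number of roots of $F_i$ modulo $\varpi$. Define $z_{\bm\alpha}$ by
$$
\mathcal Z(u_1,\ldots,u_r)=\prod_{\varpi\nmid\gn}\Bigl(1-\sum_i\rho_i(\varpi)u_i^{\deg\varpi}\Bigr)=\sum_{\bm\alpha}z_{\bm\alpha}u_1^{\alpha_1}\cdots u_r^{\alpha_r}.
$$
For $\alpha<\delta$ the Chinese remainder theorem gives $S_{\bm\alpha}=q^{\delta-\alpha}z_{\bm\alpha}$.

Let $\zeta_i(u)$ be the zeta function of the field $\Fq(t)[x]/(F_i)$, with degrees of places taken over $\Fq$. Comparing Euler factors shows that $\mathcal Z\cdot\prod_i\zeta_i(u_i)$ is holomorphic on the polydisc $|u_i|<q^{-1/2}$. By Weil's theorem, $1/\zeta_i$ is holomorphic for $|u|<q^{-1/2}$, and it vanishes at $1/q$. So $\mathcal Z/\prod_i(1-qu_i)$ is holomorphic on the polydisc. Let $\varkappa$ be its value at $(1/q,\ldots,1/q)$. Then $\varkappa$ is also the value of $\prod_i(-u_i\partial/\partial u_i)\mathcal Z$ at this point. Cauchy's estimates give
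\begin{equation}
\label{eq_main}
\sum_{\alpha<\delta}(-1)^r\alpha_1\cdots\alpha_r\,S_{\bm\alpha}=\varkappa q^\delta+O(q^{(1/2+\epsilon)d}).
\end{equation}

Let $l_i$ be the degree over $\Fq$ of the constant field of $\Fq(t)[x]/(F_i)$. Weil's theorem also gives
$$
\sum_{\deg\varpi=j}\frac{\rho(\varpi)-r}{q^j}=\frac1j\sum_i\bigl(l_i\mathbf 1_{l_i\mid j}-1\bigr)+O(q^{-j/2}).
$$
The sum of these terms over $j$ converges, and hence so does the product defining $\gS(F)$. By Abel's theorem,
\begin{equation}
\label{eq_sing}
\gS(F)=\lim_{u\nearrow1/q}\prod_\varpi\frac{1-\rho(\varpi)u^{\deg\varpi}}{(1-u^{\deg\varpi})^r}=\varkappa\prod_{\varpi\mid\gn}\Bigl(1-\frac{\rho(\varpi)}{|\varpi|}\Bigr).
\end{equation}

\sssec{End of the proof of Theorem~\ref{Th_BH}}
Suppose that $F(f)$ is not prime to $\gn$ and that $f$ contributes to \eqref{eq_BH}. Then some $F_i(f)$ is a constant times a power of a prime dividing $\gn$. There are $O(1)$ such $f$ of degree $d$, and they contribute $O(d^r)$.

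The other $f$ fall into $|\gn|\prod_{\varpi\mid\gn}(1-\rho(\varpi)/|\varpi|)$ classes $f_0$. Since $\Lambda(g)=-\sum_{a\mid g}\mu(a)\deg a$, each class contributes $\sum_{\bm\alpha}(-1)^r\alpha_1\cdots\alpha_rS_{\bm\alpha}$. This sum has $O(d^r)$ nonzero terms. Apply Proposition~\ref{Pp_sum}, with $\epsilon/2$ in place of $\epsilon$, to the terms with $\alpha\ge\delta$. Apply \eqref{eq_main} to the others. By \eqref{eq_sing}, the total is $\gS(F)q^d+O(q^{(1/2+\epsilon)d})$. \qed

\sssec{Proof of Corollary~\ref{Cor_main}}
i) We must bound the number of $f$ with $F_i(f)=u\varpi^j$ for some $i$, some $u\in\Fq^*$ and some $j\ge2$. The exponents $j\ge2n$ allow $O(q^{d/2})$ primes $\varpi$, hence $O(q^{d/2})$ values of $f$. For $2\le j<2n$, the polynomial $uy^j-F_i(x)$ is irreducible over $\Fq(t)$ and separable in $y$. By the quantitative Hilbert irreducibility theorem \cite{BE}, it becomes reducible for only $O(dq^{d/2})$ specializations $x=f\in\cP_d(\Fq)$.

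\smallskip\noindent
ii) Fix a class $f_0$. Recall that $\gn$ is a square. If $\varpi^2\mid F(f_0)$ for some $\varpi\mid\gn$, the class contributes zero. Otherwise the part of $F_i(f)$ composed of primes dividing $\gn$ does not depend on $f$ in the class. Let $\alpha_i$ be the degree of the remaining part. The class then contributes $\pm S_{\bm\alpha}$, and $\alpha\ge\deg F(f)-\deg\gn\ge\delta$. Apply Proposition~\ref{Pp_sum}. \qed

\appendix
\section{Complex polynomials with marked points}
\label{App}

\sssec{} The goal of this appendix is Proposition~\ref{Pp_loc}. No other part of the paper is used. Until Section~\ref{ss_spread} we work over $\CC$, with the classical topology and rational coefficients.

For a list $\bm\gamma=(\gamma_1,\ldots,\gamma_m)$ of complex numbers, repetitions allowed, and for $e\ge1$, put
\begin{align*}
Z_e(\bm\gamma)&=\{(W,\xi)\in\cP_e\times\CC^m\mid W(\xi_l)=\gamma_l\ \text{for all}\ l\},\\
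U(\bm\gamma)&=\{\xi\in\CC^m\mid\xi_l\ne\xi_{l'}\ \text{whenever}\ \gamma_l\ne\gamma_{l'}\}.
\end{align*}
Let $\Delta_e(\bm\gamma)$ be the cone of the pull-back $\RG(U(\bm\gamma))\to\RG(Z_e(\bm\gamma))$. We deduce Proposition~\ref{Pp_loc} from the following theorem of Lefschetz type.

\begin{Pp}
\label{Pp_Lef}
The complex $\Delta_e(\bm\gamma)$ lies in degrees $\ge e-1$.
\end{Pp}

\ssec{Behaviour at infinity}

\sssec{}
\label{ss_adm}
Fix a finite set $\Gamma\subset\CC$ containing the $\gamma_l$. Write $Z=Z_e(\bm\gamma)$. The projection $\pi:Z\to\cP_e$ is finite. For $I\subset\{1,\ldots,m\}$ let $Z_I\subset Z$ be given by $\xi_l=0$ for $l\in I$. For $v\in\Gamma$ and $1\le o\le e$ put
$$
E_{v,o}=\{W\in\cP_e\mid\ord_0(W-v)=o\}.
$$
Its closure $\bar E_{v,o}$ is an affine space of dimension $e-o$.

A tangent vector at $W\in\cP_e$ is a polynomial $\dot W$ of degree $<e$. Call it \emph{admissible} if $\dot W/W'$ is regular at all points of $W^{-1}(\Gamma)$ and, in case $W(0)\in\Gamma$, vanishes at $0$.

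Admissible vectors are annihilated by the singular support of $\pi_*\QQ_{Z_I}$. They are tangent to $E_{v,o}$, and are annihilated by the singular support of $\pi_*\cL$ for any local system $\cL$ on $\pi^{-1}(E_{v,o})$. To see this, work near a point $W_0$. Factor $W'=R_WH_W$ holomorphically in $W$, where $R_W$ is monic and collects the roots close to $W_0^{-1}(\Gamma)$. Put $\iota=1$ if $W_0(0)\in\Gamma$, and $\iota=0$ otherwise. An admissible vector at $W_0$ has the form $t^\iota R_{W_0}g$ for a polynomial $g$. It extends to the vector field $t^\iota R_Wg$, which lifts to $Z$ by
$$
\dot\xi_l=-(t^\iota g/H_W)(\xi_l).
$$
The flow preserves all $Z_I$ and all $E_{v,o}$. So our sheaves are locally constant along its trajectories.

\sssec{} For $W=t^e+\sum_{i=1}^ew_it^{e-i}$ put $\varrho(W)=\sum_i|w_i|^{2\cdot e!/i}$.

\begin{Lm}
\label{Lm_inf}
For every $T>0$ there is $R_0$ with the following property. If $|W(0)|\le T$ and $\varrho(W)\ge R_0$, there is an admissible $\dot W$ such that $d\varrho(\dot W)>0$, and such that $\dot W/(tW')$ is regular at $0$ with positive real part there.
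\end{Lm}

\begin{proof}
Suppose that this fails for a sequence $W_j$ with $\varrho(W_j)\to\infty$. Choose positive $u_j\to\infty$ so that $B_j(t)=u_j^{-e}W_j(u_jt)$ satisfies $\varrho(B_j)=1$. We may assume that $B_j\to B$. Then $B(0)=0$ and $B\ne t^e$, so $e'=\ord_0B$ satisfies $1\le e'<e$.

The vector $\dot B=eB-tB'$ generates the rescaling, so $d\varrho(\dot B)>0$. The function $\dot B/(tB')$ is regular at the zeros of $B$, and its value at $0$ is $e/e'-1>0$. Write $B'=RH$ with $R=\gcd(B,B')$. Then $H$ does not vanish at the zeros of $B$, and $\dot B=tRg$ for a polynomial $g$.

Factor $B_j'=R_jH_j$ with $R_j\to R$, and put $\dot B_j=tR_jg$. Then $\dot B_j\to\dot B$ and $\dot B_j/(tB_j')=g/H_j$. The points where $B_j$ takes a value in $u_j^{-e}\Gamma$ tend to zeros of $B$. So for large $j$, scaling $\dot B_j$ back gives a vector at $W_j$ with all the required properties. This is a contradiction.
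\end{proof}

\begin{Lm}
\label{Lm_Morse}
Let $\cL$ be a local system on $\pi^{-1}(E_{v,o})$, and let $j:E_{v,o}\to\bar E_{v,o}$ be the inclusion. Then $\RG(\bar E_{v,o},j_!\pi_*\cL)$ lies in degrees $\ge e-o$.
\end{Lm}

\begin{proof}
We may assume $o<e$. The scheme $\pi^{-1}(E_{v,o})$ is a local complete intersection of dimension $e-o$. So $\cK=\pi_*\cL[e-o]$ is perverse. Let $f(W)$ be the coefficient of $t^o$ in $W$. Then $E_{v,o}=\{f\ne0\}$ in $\bar E_{v,o}$.

Suppose that $W\in E_{v,o}$ has a critical value outside $\Gamma$. Then $tR_W$ has degree $<e$, it is admissible, and $df(tR_W)\ne0$. By the Riemann existence theorem, only finitely many $W\in\cP_e$ with $W(0)=v$ have all their critical values in $\Gamma$. So $d\log|f|$ meets $\SSu(\cK)$ over finitely many points.

Let $B$ be the compact set $\{\varrho\le R\}$ in $\bar E_{v,o}$. Take $R$ so large that these points lie in the interior of $B$, that Lemma~\ref{Lm_inf} applies on its boundary, and that $\RG(\bar E_{v,o},j_!\cK)=\RG(B,j_!\cK)$. At a boundary point with $f\ne0$, the vector $\dot W$ of Lemma~\ref{Lm_inf} satisfies
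$$
d\varrho(\dot W)>0,\qquad d\log|f|(\dot W)=o\cdot\on{Re}\bigl(\dot W/(tW')\bigr)(0)>0.
$$
Hence neither $d\varrho$ nor any covector $d\log|f|+u\,d\varrho$ with $u\ge0$ lies in $\SSu(\cK)$. It follows that, over the boundary, $d\log|f|$ avoids the singular support of $\cK\otimes\QQ_B$.

Apply the microlocal Morse lemma (\cite{KS}, Section~5.4) to the sets $B\cap\{|f|<y\}$. For small $y>0$ the cohomology of $j_!\cK$ on this set is zero, since $B$ is compact and $j_!\cK$ vanishes on $f=0$. As $y$ grows, the cohomology changes only at the finitely many interior points above. Each of them contributes the perverse vanishing cycles of $\cK$ for $\log f$ at an isolated point of their support. These lie in degree $0$. So $\RG(B,j_!\cK)$ lies in degree $0$.
\end{proof}

\ssec{Proof of Proposition~\ref{Pp_Lef}}

\sssec{} We use induction on the length of the list, for all $e$ at once. For length at most one, both spaces are contractible. Consider a list of two distinct numbers. If $e\ge2$, then $Z_e\to U$ is a bundle of affine spaces. If $e=1$, we need only injectivity on $\Hh^0$, which is clear.

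Write any other list, after reordering, as $(\bm\gamma,\gamma_0)$, where $\gamma_0$ is a value of maximal multiplicity and $\bm\gamma$ has length $m$. Let $\Gamma$ be the set of its values. If some value $v\ne\gamma_0$ occurs at least $u$ times, then $m+1\ge2u$. So either $u\le1$ or $u+1\le m$. In both cases we already know that
\begin{equation}
\label{eq_ind}
\Delta_o(0^u,1)\ \text{lies in degrees}\ \ge o-1\ \text{for all}\ o\ge1,
\end{equation}
where $0^u$ stands for $u$ zeros.

Put $Z=Z_e(\bm\gamma)$ and $U=U(\bm\gamma)$. Let $\varphi:Z\to\CC$ be the function $W(0)$. Let $j:U'\to U$ be the open set where $\xi_l\ne0$ for all $l$ with $\gamma_l\ne\gamma_0$. Translating the last point to $0$ gives
$$
Z_e(\bm\gamma,\gamma_0)\simeq\CC\times\varphi^{-1}(\gamma_0),\qquad U(\bm\gamma,\gamma_0)\simeq\CC\times U'.
$$
Let $\cJ$ be the pull-back of $j_*\QQ$ to $Z$. It equals $\QQ$ on $\varphi^{-1}(\gamma_0)$. The map that we have to study is the composition
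\begin{equation}
\label{eq_two}
\RG(U,j_*\QQ)\to\RG(Z,\cJ)\to\RG(\varphi^{-1}(\gamma_0),\QQ).
\end{equation}
We show that both arrows have cones in degrees $\ge e-1$.

\sssec{The first arrow}
The complement of $U'$ is a union of coordinate hyperplanes. So $\mathcal H^i(j_*\QQ)$ is the sum of the constant sheaves on the sets $U_I=\{\xi_l=0,\ l\in I\}$, where $I$ runs through the $i$-element sets of indices with $\gamma_l\ne\gamma_0$.

If two indices in $I$ carry different values, then $U_I$ and $Z_I$ are both empty. Otherwise $Z_I\to U_I$ is, up to translation, the map attached to the list obtained from $\bm\gamma$ by merging the indices of $I$. This list has length $\le m$, and the induction hypothesis applies to it.

\sssec{Vanishing cycles}
\label{ss_van}
For $v\in\Gamma-\{\gamma_0\}$, let $\Phi_v$ be the cone of the map from $\cJ|_{\varphi^{-1}(v)}$ to the nearby cycles of $\cJ$ along $\varphi=v$. We claim that on $\pi^{-1}(E_{v,o})$ the cohomology sheaves of $\Phi_v$ are local systems and vanish in degrees $<o-1$.

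Consider a point $(W_0,\xi)$ of this set, and let $u$ be the number of $l$ with $\xi_l=0$. These indices have $\gamma_l=v$. For $W$ near $W_0$ we use the versal unfoldings of the germs of $W_0$ at the points of $W_0^{-1}(\Gamma)$. At $0$, a holomorphic change of coordinate fixing $0$ turns $W-v$ into a polynomial $\bar W\in\cP_o$. At each of the other points, a change of coordinate turns $W$ into a constant plus a monic polynomial whose roots sum to zero.

The map from $W$ to this collection of polynomials is a submersion. Indeed, its differential is identified with reduction modulo $tR_{W_0}$, a polynomial of degree $\le e$. So $Z$ is locally the product of $Z_o(0^u)$ with another analytic space. Both $\varphi=v+\bar W(0)$ and $\cJ$ come from the first factor. This factor is a weighted cone, and $\pi^{-1}(E_{v,o})$ is the preimage of its vertex. This proves local constancy.

The stalk of $\cJ$ at the vertex is $\RG((\CC^*)^u)$. By homogeneity, the Milnor fibre is homotopy equivalent to the subset $\bar W(0)=1$ of $Z_o(0^u)$. Hence the stalk of $\Phi_v$ is $\Delta_o(0^u,1)$. The claim follows from \eqref{eq_ind}.

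Filter $\varphi^{-1}(v)$ by the order $o$ and apply Lemma~\ref{Lm_Morse}. We find that
\begin{equation}
\label{eq_Phi}
\RG(\varphi^{-1}(v),\Phi_v)\ \text{lies in degrees}\ \ge(o-1)+(e-o)=e-1.
\end{equation}

\sssec{The second arrow}
The singular support of $\pi_*\cJ$ annihilates admissible vectors, since this holds for its cohomology sheaves. The vector of Lemma~\ref{Lm_inf} has $\dot W(0)=0$. So, over a bounded disc and for large $\varrho$, the covector $d\varrho$ is not the sum of an element of $\SSu(\pi_*\cJ)$ and a covector pulled back by $\varphi$.

By (\cite{KS}, Proposition~5.4.17), over this disc $\varphi_*\cJ$ can be computed on $\{\varrho\le R\}$ for any large $R$, and its singular support satisfies the same estimate as for a proper map. Letting $R$ grow, we see that its stalks and vanishing cycles are also computed as for a proper map.

If $W(0)\notin\Gamma$, the complex multiples of $R_W$ are admissible, and $d\varphi(R_W)=R_W(0)\ne0$. So $\varphi_*\cJ$ is locally constant outside $\Gamma$. Retract $\CC$ onto a union of paths from $\gamma_0$ to the other points of $\Gamma$, disjoint apart from their common origin. This identifies the cone of the second arrow in \eqref{eq_two} with
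$$
\bigoplus_{v\in\Gamma-\{\gamma_0\}}\RG(\varphi^{-1}(v),\Phi_v).
$$
By \eqref{eq_Phi}, the proof of Proposition~\ref{Pp_Lef} is finished. \qed

\ssec{Proof of Proposition~\ref{Pp_loc}}

\sssec{} First let $c_1,\ldots,c_n$ be distinct complex numbers. Let $\bm\gamma$ be a list of length $m$ in which $c_i$ occurs $m_i$ times, with $\sum_im_i=m$. The product $\Pi$ of the symmetric groups on $m_i$ letters acts on $Z=Z_e(\bm\gamma)$ and on $U(\bm\gamma)$. Let $Z^\circ\subset Z$ be the locus where the $\xi_l$ are distinct. Then $Y^{\loc}_{e,m}$ is the disjoint union of the quotients $Z^\circ/\Pi$ over all $(m_i)$. So we must bound the degrees of the sign part $\Hh^*_c(Z^\circ)^{\sgn}$.

Put $a_i=\prod_{\gamma_l=c_i}(t-\xi_l)$. Let $\wt Z\subset Z$ be defined by the $m$ equations $W-c_i\equiv0\bmod a_i$. It contains $Z^\circ$, and it is smooth of dimension $e$. Indeed, let $w$ be a root of $a_i$ at which $W-c_i$ has order $o$. Moving a point $\xi_l$ away from $w$ contributes to the differential of the equations an element of order exactly $o-1$ at $w$, and nothing at the other roots. So it suffices to prescribe $\dot W$ modulo $(t-w)^{o-1}$ for all such $w$. This is possible because $\sum(o-1)\le\deg W'<e$.

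Every point of $Z-Z^\circ$ is fixed by a transposition in $\Pi$. So the constant sheaves on $Z$ and on $\wt Z$, and the one on $Z^\circ$ extended by zero, have direct images to $\cP_e$ with the same sign part. Poincar\'e duality on $\wt Z$ now shows that
\begin{equation}
\label{eq_dual}
\Hh^{2e-i}_c(Z^\circ)^{\sgn}\ \text{is dual to}\ \Hh^i(Z)^{\sgn}.
\end{equation}

\sssec{} By Brieskorn's theorem \cite{Bri}, the ring $\Hh^*(U(\bm\gamma))$ is generated by the classes of the forms $d\log(\xi_l-\xi_{l'})$ with $\gamma_l\ne\gamma_{l'}$. A product of $i$ of them corresponds to a graph with $i$ edges on $\{1,\ldots,m\}$, whose vertices are coloured by the $\gamma_l$. The product vanishes unless the graph is a forest, in which case it has $m-i$ components.

Suppose that two components are isomorphic as coloured trees, each with $u$ vertices. Exchanging them is a permutation of sign $(-1)^u$, and it multiplies the product by $(-1)^{u-1}$. So the product has zero sign part.

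Let $C'$ be the number of isomorphism classes of $n$-coloured trees with at most $1/\eta$ vertices. A forest with pairwise nonisomorphic components has at most $C'+\eta m$ components. Hence $\Hh^i(U(\bm\gamma))^{\sgn}=0$ for $i<m-\eta m-C'$.

For $e\le m$, Proposition~\ref{Pp_Lef} gives $\Hh^i(Z)^{\sgn}=0$ for $i<e-1-\eta m-C'$. By \eqref{eq_dual}, the vanishing in Proposition~\ref{Pp_loc} holds over $\CC$ for all $1\le e\le m$, with $C=C'+1$.

\sssec{}
\label{ss_spread}
The varieties $Y^{\loc}_{e,m}$ and their sign sheaves are defined over the ring
$$
\ZZ\bigl[1/(2\ell),\,c_1,\ldots,c_n,\,1/(c_i-c_j)\ (i\ne j)\bigr].
$$
Their cohomology groups with compact support are the stalks of constructible sheaves on its spectrum. For $1\le e\le m<N$ and $i>e+\eta m+C$, only finitely many of these sheaves are nonzero. By the comparison theorem, they vanish at all points of characteristic zero. The set of points where one of them has a nonzero stalk is constructible. Its image in $\on{Spec}\ZZ$ is therefore constructible and misses the generic point, so it is a finite set of primes. Take $p_2$ larger than these primes. \qed

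\end{document}
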